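\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\pp}{\mathsf p}
\newcommand{\ww}{\mathsf w}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Blow-up for supercritical wave equations]{Blow-up For $3D$ Defocusing Supercritical Wave Equations With A Smooth Force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every odd $p\geq 7$ there is a smooth, compactly supported force $f$ for which the complex-valued solution of $\partial_{TT}u-\triangle u=-|u|^{p-1}u+f$ on $\R^{1+3}$ with zero data blows up in finite time. This covers all the energy-supercritical odd powers, and it is false for $p=3,5$. The singularity is produced by an infinite cascade of resonant interactions. Our proof needs the force, and the unforced problem is not settled here.
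\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{NLW}
\partial_{TT}u-\triangle u=-|u|^{p-1}u+f,\qquad (u,\partial_Tu)(0)=(u_0,u_1),
\end{equation}
for a complex scalar field $u(T,X)$, $X\in\R^3$. The power $p$ is an odd integer, and $u_0,u_1,f$ are smooth and compactly supported. There is a unique smooth solution on a maximal interval $[0,T_{\max})$, and it is unbounded if $T_{\max}<\infty$. The scaling exponent is $s_p=\frac32-\frac2{p-1}$, so the energy is supercritical exactly when $p>5$.

Let first $f=0$. Solutions are global for $p<5$ \cite{J} and for $p=5$ \cite{St,G,SS}. For $p>5$, a bound on the critical Sobolev norm implies scattering \cite{KM,KV}. Tao \cite{Tlog} proved global regularity for a logarithmically supercritical equation with radial data. Colombo and Haffter \cite{CH} treated powers close to $5$, the closeness depending on the data. Roy \cite{R} showed that, at any power, a scattering conjecture and a Kenig--Merle type condition together give global regularity for some barely supercritical equation. Behind these works is the question \cite{B} of whether the defocusing sign still prevents singularities when $p>5$.

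In the other direction, Tao \cite{Tsys} obtained blow-up for $3D$ systems with a specially designed potential, and in \cite{Tnls} for Schr\"odinger systems with a smooth force. Following the work \cite{MRRS} on the Schr\"odinger equation, blow-up for the unforced scalar wave equation was proved for certain powers in dimensions $d\geq4$: see \cite{SWZ,BC} for complex solutions and \cite{CIP,SWZ2} for real ones. The imploding fluid profiles used in \cite{SWZ,BC,SWZ2} do not exist when $d=3$ \cite{SWZ2}. Our main result concerns $d=3$ and starts at the first supercritical odd power.

\begin{thm}\label{main}
Let $p\geq7$ be odd.
\begin{enumerate}
\item There is $f\in C_c^\infty((0,\infty)\times\R^3)$ such that the solution of \eqref{NLW} with $u_0=u_1=0$ has $T_{\max}<\infty$.
\item For all $k$ and $\epsilon>0$ there are smooth, compactly supported $u_0,u_1,f$ with $\|f\|_{C^k(\R^{1+3})}\leq\epsilon$ and $T_{\max}\leq\epsilon$.
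\end{enumerate}
\end{thm}

\begin{rem}
The range is sharp among odd powers. The energy is bounded in terms of the data and $\|f\|_{L^1_TL^2_X}$, which gives global existence for $p=3$. For $p=5$ one applies the spacetime bound of \cite{BG} and the standard perturbation lemma on finitely many intervals where $\|f\|_{L^1_TL^2_X}$ is small.
\end{rem}

\begin{rem}
Theorem \ref{main} rules out any proof of global regularity for these powers that tolerates a smooth source. It does not disprove the scattering conjecture of \cite{R}, which is about $f=0$. It says nothing about real solutions or non-integer powers.
\end{rem}

We now set up the construction. Write $p=2q+1$ and $X=(X_1,X')$. For $T+X_1<0$ we use the classical plane wave coordinates
\[
s=-\frac1{T+X_1},\qquad y=sX',\qquad v=T-X_1+s|X'|^2,\qquad u=sw .
\]
The chain rule gives
\begin{equation}\label{rosen}
\partial_{TT}u-\triangle u+|u|^{2q}u=s^3\big(4w_{sv}-\triangle_yw+s^{2q-2}|w|^{2q}w\big).
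\end{equation}
The cone $|X|\leq -T$, with one generator removed, becomes $\{v\leq0\}$.

\subsection*{Cycles and frames}
The solution is built in \emph{cycles} $n\geq n_0$, with $n_0$ large. The index $n$ is usually omitted, and a subscript $+$ refers to cycle $n+1$. Constants do not depend on $n$, and $A\ll B$ means that $A/B\to0$ as $n\to\infty$. Let $\kappa$ be a small constant and put
\begin{gather*}
L=n^2,\quad S=L^{-3},\quad J=\lceil\log^2n\rceil,\quad \lambda=1+\cos\tfrac\pi{32},\quad K=\lambda^J,\quad\delta=K^{-\frac1{1000q}},\\
I_i=\delta^4\lambda^{-1.02i}\quad(0\leq i\leq J),\\
t_i^{2q-1}I_i^q=\delta\lambda^i,\qquad c_i=\kappa St_0^{-1}\lambda^{-0.99i}\quad(0\leq i<J),\\
c_J=c_{J-1},\qquad \Theta=\delta^4t_0\leq\delta,\qquad V=10^6S/t_0 .
\end{gather*}
Note that $\lambda^{1.01}>2$, and that $n^C\delta\ll1$ for every $C$.

Each cycle has a \emph{frame}, obtained by rescaling $s,v,w$ and translating $v$. With $s=t+x$ and $v=t-x$, the bracket in \eqref{rosen} becomes a constant multiple of
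\[
Pw=\frac1{2N}\big(\partial_t^2-\partial_x^2-\ell^2\triangle_y\big)w+g|w|^{2q}w,\qquad g=L^4s^{2q-2}.
\]
We start with $N=1/\ell=\exp(n_0\log^2n_0)$. The next frame is given by $s=\rho s_+$, $v=v_*+hv_+$, $w=Aw_+$, where
\begin{equation}\label{frame}
\begin{gathered}
h=3c_J\Theta/S_+,\qquad A^2=\kappa I_J,\qquad L^4\rho^{2q-1}A^{2q}=L_+^4\omega_*,\\
N_+=\omega_*hN,\qquad \ell_+^2=\rho h\ell^2 .
\end{gathered}
\end{equation}
The numbers $\omega_*\sim K$ and $v_*=\rho-2+o(1)$ are fixed below. Since $q\geq3$, we have $0.51<\frac{1+1.02q}{2q-1}\leq0.812$. Hence
\begin{equation}\label{sizes}
\begin{gathered}
K^{0.51}\leq\rho\leq K^{0.82},\qquad t_{J-1}\ll\rho\sim\rho_+,\qquad h\sim\delta^4K^{-0.99},\\
K^{0.008}\leq N_+/N\leq K^{0.01},\qquad \log N\sim n\log^2n,\qquad \ell\leq1/N .
\end{gathered}
\end{equation}
The origins of the successive $v$-axes converge to $v_\infty=v_*+o(1)$, which we take as the origin of $v$ in \eqref{rosen}. We only work in $\{v\leq v_\infty\}$. Cycle $n$ lives in
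\[
U_n=\{s\geq\tfrac12,\ \ s/10-4\rho\leq v\leq v_\infty,\ \ |y|\leq2\},
\]
and $U_n\cap U_{n+2}=\emptyset$.

Put $\eps=N^{-1/100}$. The letter $M$ denotes a bound of the form $\exp((\log n)^C)$, where $C$ may depend on anything but $n$. A function is \emph{moderate} if each derivative has such a bound on $U_n$. It is \emph{negligible} if each derivative is $O(N^{-k})$ for all $k$. For instance $e^{-cL}$ is negligible. Passing to a neighbouring frame costs a factor $M$.

\subsection*{Modes and reactions}
To $k=(k_0,k_1,k_2)\in\R\times\R\times\R^2$ we attach the phase $N(-k_0t+k_1x+k_2\cdot y/\ell)$ and the square $k^2=k_0^2-k_1^2-|k_2|^2$. A \emph{mode} $j$ has a phase $\theta_j$ with null vector $k_j=\omega(1,\beta,\sqrt{1-\beta^2}e^{i\alpha})$. We call $\omega>0$ its frequency, $\beta$ its velocity, $\alpha$ its azimuth and $dv/ds=\frac{1-\beta}{1+\beta}$ its slope.

A \emph{reaction} splits a future timelike vector $Q$ into two null vectors, a \emph{signal} $b$ and an \emph{idler} $b^*$. The direction $\hat k$ of the signal is arbitrary, and
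\begin{equation}\label{split}
k_b=\frac{Q^2}{2Q\cdot\hat k}\,\hat k,\qquad k_{b^*}=Q-k_b .
\end{equation}
There are two kinds of reactions, \emph{amplifiers} and \emph{gate reactions}. For these, $Q$ and the constants in the phases are such that, respectively,
\begin{equation}\label{rel}
\theta_b+\theta_{b^*}=\theta_{a_1}+2\theta_{a_2}-\theta_{a_3},\qquad
\theta_b+\theta_{b^*}=\theta_{a_1}+\theta_{a_2}+H_b\phi .
\end{equation}
The inputs $a_i$ are always earlier signals. A cycle consists of the following reactions.
\begin{itemize}
\item Four amplifiers, each with three inputs called \emph{pumps}. Their signals $d_1,\dots,d_4$ have velocities $-V,-2V,0,-\frac12$, slopes $m_1,\dots,m_4$ and azimuths $0,\pi,0,0$. The pairs $(d_3,d_3^*)$ and $(d_4,d_4^*)$ are the \emph{gates}.
\item Thirty-two reactions with inputs $d_1,d_2$ and gate $d_3$. Their signals form \emph{generation} $0$. They have velocity $-c_0$ and equally spaced azimuths.
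\item For $1\leq i\leq J$, one reaction with gate $d_3$ for each of the $32$ pairs of neighbours in generation $i-1$. The signal has velocity $-c_i$ and the bisecting azimuth. These signals form generation $i$. We let $\omega_*$ be one of the frequencies of generation $J$.
\item Twelve \emph{launches}, with gate $d_4$, whose inputs are disjoint pairs of neighbours in generation $J$. Their signals are the next pumps, and their signals and idlers are counted in cycle $n+1$. In that frame the pumps of amplifier $r$ have azimuth $0$, the pump $a_1$ has slope $m_r/2$, and $a_2,a_3$ have a common slope $(\frac32+o(1))m_r$. This slope is chosen so that the vector $Q$ of the amplifier has slope $m_r$.
\end{itemize}
Number all the gates consecutively. A gate with number $\nu$ and velocity $\beta$ has the \emph{slow phase} $\phi=\eps^{-r}(x-\beta t)$, where $1\leq r\leq6$ and $r\equiv\nu \pmod 6$. The $i$-th reaction using this gate has $H_b=(100q)^i\leq M$.

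The directions above are \emph{nominal}, and the true ones will differ by at most $M\eps^7$. The nominal velocity of $d_r^*$ is that of $d_r$. For the other idlers it is $(\omega_1\beta_1+\omega_2\beta_2-\omega_b\beta_b)/(\omega_1+\omega_2-\omega_b)$. From now on $\beta_j$ is the nominal velocity. We put $\mathcal X_j=\omega_j(\partial_t+\beta_j\partial_x)$ and call its integral curves \emph{rays}.

A \emph{word} $\ww$ is a list of modes, with signs that add up to $1$. Its phase $\theta_\ww$ is the signed sum of their phases. Two words are \emph{equivalent} if they differ by an integer combination of the relations \eqref{rel}, slow phases being ignored. A phase $\theta_\ww+\mathbf l\cdot\phi$, with $\mathbf l$ an integer vector, is \emph{resonant} if \eqref{rel} reduces it to some $\theta_j$, or, when $j$ belongs to a gate, to $\theta_j$ plus a multiple of the slow phase of that gate.

We use the name of a mode, or the symbol $a_j$, for its envelope. It is a function of $(t,x,y)$, and for a gate also a periodic function of its own slow phase. Let $F_j(a)e^{i\theta_j}$ be the resonant part of $|w|^{2q}w$ attached to $j$, where $w=\sum a_je^{i\theta_j}$. The \emph{envelope system} is
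\begin{equation}\label{env}
\mathcal X_ja_j+igF_j(a)=0 .
\end{equation}

\subsection*{Main ideas}
The amplifiers magnify negligible seeds, supplied by the force, into waves of any prescribed shape. Two of these waves carry the energy. The gates consist of thin strips with modulated intensity. The modulation provides the small momentum missing from one chosen four-wave interaction, and so turns it on inside one strip. Through $J$ generations the frequency grows by $K$ and the thickness shrinks by $K^{0.99}$, while only a factor $K^{0.01}$ of the energy is lost. The new pumps are weaker than the old ones, but the coupling $g$ has made up for this by $s=\rho$. The cycles shrink because $\rho h\ll1$, which would fail for $p=5$.

Several ingredients come from elsewhere. Amplifying each layer from a negligible seed, and leaving the errors to a smooth force, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} for fluids; see also \cite{ABC,O}. Multiphase geometric optics is developed in \cite{JMR}. Moving energy to high frequencies through generations of resonant modes is an idea of \cite{CKSTT}. The gates are a form of quasi-phase matching \cite{ABDP}.

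Theorem \ref{main} follows from three propositions. Put $n_1=n_0+3$.

\begin{prop}[\textbf{non-resonance}]\label{P1}
The modes can be chosen so that the following holds.
\begin{enumerate}
\item The modes of the amplifiers have frequencies $\sim1$. Generation $i$ and its idlers have frequencies $\sim\lambda^i$.
\item Let $\ww$ be a word of bounded length in the modes of cycles $n,n+1$, with $n\geq n_1$. Let $\mathbf l\cdot\phi$ involve the slow phases of these cycles, with $|\mathbf l|\leq\eps^{-1/2}$. If $\theta_\ww+\mathbf l\cdot\phi$ is not resonant, then its vector satisfies $N|k^2|\geq(M\eps)^{-1}$.
\end{enumerate}
\end{prop}

In the next two statements we start from the pumps of cycle $n_1$, on the line $s=1$ of that frame. Given weights $W_j$, a family $(a_j)$ is \emph{admissible} if it is smooth and each derivative of $a_j$ is bounded by $MW_j$.

\begin{prop}[\textbf{the cascade}]\label{P2}
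There are weights $W_j$, with $0\leq W_j\leq1_{U_n}$ for $j$ in cycle $n$, such that
\begin{equation}\label{weights}
\min_{i\in\ww}W_i\leq W_j\quad\text{whenever $\ww$ is equivalent to $j$},
\end{equation}
and there is an admissible family $a$ that solves \eqref{env} up to a negligible error. In every frame there is a point with $s=1$ where one envelope has modulus $1+o(1)$ and the others vanish.
\end{prop}

\begin{prop}[\textbf{the linearized system}]\label{P3}
Let $k\geq0$. If $(\eps^{-k}r_j)$ is admissible, then there is $\dot a$, with $(\eps^{-k}\dot a_j)$ admissible, such that $\mathcal X_j\dot a_j+igF_j'(a)\dot a=r_j$ up to a negligible error.
\end{prop}

\section{Proof of Proposition \ref{P1}}

Put $\mu=\omega(1+\beta)$. Assume by induction that the pumps have $\mu=2\sin^2\frac\pi{32}+o(1)$; in cycle $n_0$ we choose them so. In every reaction $Q^2\sim|Q|^2$, so both outputs have frequency $\sim|Q|$. This settles the amplifiers and generation $0$. For generation $i\geq1$, \eqref{split} gives
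\[
\frac1{\omega_b}=\frac1{2\lambda}\Big(\frac1{\omega_1}+\frac1{\omega_2}\Big)\big(1+O(c_{i-1})\big).
\]
Now $\sum c_i=o(1)$, and repeated averaging of neighbours on $\mathbb Z/32$ converges to a constant. So the frequencies are $\sim\lambda^i$, and those of generation $J$ are all $(1+o(1))\omega_*$.

A launch has $\hat k=(1,1,0)+o(1)$. Hence $\omega_b=(\sin^2\frac\pi{32}+o(1))\omega_*$, and its idler has velocity between $-0.005$ and $-0.004$. By \eqref{frame} the induction closes. The slope of $k_{a_1}+2k_{a_2}-k_{a_3}$ is a mean of the two pump slopes with weights $\frac12+o(1)$, so the required slope of $a_2,a_3$ exists by continuity. This proves (1).

Signed sums of modes, modulo the relations, form a free abelian group. A basis is given by the signals and the pumps of cycle $n_0$. For an element $\xi$, let $k(\xi)$ be the corresponding combination of the basis vectors.

We choose the true signals one at a time. For a given reaction, a Lorentz transformation and a dilation, both moderate, make $Q=(2,0)$ and $k_b=(1,\mathbf n)$ with $\mathbf n\in S^2$. We pick $\mathbf n$ in the cap of radius $\eps^7$ around its nominal value. Let $\xi=mb+\xi'$ with $m\neq0$, where $\xi'$ involves only the $n$ preceding basis elements, and let $l$ be the $\ell^1$ norm of $\xi$. Write $k(\xi')=(k_0',\mathbf k')$. Then
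\[
k(\xi)^2=A_0+B_0\cdot\mathbf n,\qquad A_0=k_0'(k_0'+2m)-|\mathbf k'|^2,\qquad B_0=-2m\mathbf k',
\]
and therefore
\begin{equation}\label{AB}
|A_0|+|B_0|\gtrsim\min\big(1,\,|k(\xi')|,\,|k(\xi')+mQ|\big).
\end{equation}
The inequalities
\begin{equation}\label{gen}
|k(\xi)|\geq n^{-2l}\eps^7,\qquad |k(\xi)^2|\geq n^{-2l}\eps^{14}(|A_0|+|B_0|)
\end{equation}
fail on a proportion $O(n^{-2l})$ of the cap. There are at most $(3n)^l$ such $\xi$ for each $l$. So some $\mathbf n$ satisfies \eqref{gen} for all of them.

Let $\xi$ be the class of a word as in (2), and let $b$ be the last signal in it. The coefficients of $\xi$ add up to $1$. So $\xi=b$ if $\xi'=0$, and $\xi=b^*$ if $\xi'+m(b+b^*)=0$. In all other cases the first inequality in \eqref{gen} applies to these two nonzero elements, since a cycle has only $O(J)\ll n$ signals. With \eqref{AB} this gives $|k(\xi)^2|\geq\eps^{21}/M$. The slow phases change the vector by $O(M\eps^{93})$, so (2) holds.

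Suppose finally that the word is equivalent to a mode $j$. The phase is $\theta_j+\sum l_\nu\phi_\nu$, where $|l_\nu|\leq2\eps^{-1/2}$ and the gates involved have distinct exponents $r_\nu$. Up to $O(\eps^{80})$, $Nk^2$ is a sum of one term for each gate. If $j$ belongs to gate $\nu$, this term is $O(M\eps^{1/2})$. Otherwise its size is $|l_\nu|\eps^{-r_\nu}$ up to a factor $M$, since by the list of modes the velocities of $j$ and of the gate differ by at least $1/M$. For a non-resonant phase some term of the second kind is nonzero, and the one with the largest $r_\nu$ dominates. This proves (2).

\section{Proof of Proposition \ref{P2}}

Each reaction takes place in a small \emph{zone}. The terms of $F_j$ that use no relation have the form $\Omega_ja_j$, where $\Omega_j$ is a polynomial with positive coefficients in the intensities $|a_i|^2$, averaged over the slow phases on which $a_j$ does not depend. Such terms only rotate the phase of $a_j$ along its rays.

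We first solve a \emph{reduced system}. It keeps these terms and, in the zone of a reaction, the terms that use multiples of its relation. For a gate it also keeps all the other real multiples of its envelope. Lemma \ref{Lstr} will show that nothing has been lost.

\subsection{Layout}
Put $t_J=0.9\rho$, $x_0=0$ and $x_{i+1}=x_i-c_i(t_{i+1}-t_i)$. The central ray of generation $i$ passes through $(t_i,x_i)$. Let $Z$ be the point with $s=\rho-2$ on the central ray of generation $J$, and let $v_*$ be its $v$-coordinate.

Amplifier $r$ is centred at $s=s_0:=1+10^4S$, on the ray of $d_r$ through $(t_0,0)$ if $r\leq3$, and through $Z$ if $r=4$. The central rays of its pumps pass through this centre. Near it we use the coordinates $\tau=(s-s_0)/S$ and $z=(v-m_rs)/S+\mathrm{const}$, which vanish at the centre.

Each gate reaction has its own \emph{strip}, parallel to the rays of its gate. Strips are placed side by side in \emph{bundles}. The $32$ strips that create generation $i$ form a bundle starting at $(t_i,x_i)$. There are eight launch bundles, one for each pump $a_1$ and one for each pair $a_2,a_3$. Each starts where the central ray of its pumps meets that of generation $J$. By \eqref{sizes}, for $\kappa$ small,
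\begin{equation}\label{geom}
|x_J|\leq S/10,\qquad \rho h\ll c_J\rho\ll S .
\end{equation}
The launch bundles start within $O(\rho h)$ of $Z$, at times at least $10^4c_J\Theta$ apart. To each bundle we attach the numbers
\[
\begin{array}{lllll}
\text{generation } i:& I=I_i,&\pp=\lambda^ic_i,&D=t_i/\Theta,&R=D^{3/4},\\
\text{launch}:& I=I_J,&\pp=K,&D=\rho/(c_J\Theta),&R=\delta/I_J,
\end{array}
\]
and the value $g_0$ of $g$ at its starting point.

Apart from the gate, the waves present there all cross the bundle in the same direction, with $p_j:=\omega_j|\beta_j-\beta_{\rm gate}|\sim\pp$. We call $p_j|a_j|^2$ the \emph{flux}. In a strip, let $\tau$ be the distance in $x$ from the entry edge, in units of $\pp/(g_0R^{q-1}I^q)$. The strip is $0\leq\tau\leq L$.

For generation $i$ put $\sigma=(t-t_i)/\Theta$. We use $\sigma$ to label the rays. For a launch, $\sigma$ is the affine function of $t$ that equals the label of generation $J$ on the entry edge. Then $\mathcal X_j$ is proportional to $\partial_\tau+\eta_j\partial_\sigma$ with $|\eta_j|\sim\eta$. Here $\eta=\delta^{-1}L^{-4}DR^{1-q}$ for generations $i<J$, and $\eta=L^{-4}DR^{1-q}$ otherwise. We have
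\begin{equation}\label{small}
\eta,\quad 1/R,\quad R/D,\quad RI\ \leq\ \delta .
\end{equation}
For the generations this follows from $\delta^{-4}\leq D\leq\delta^{-4}\lambda^{0.82i}$. For the launches it follows from $K^{1.5}\leq D\leq K^{1.82}$ and $K^{1.02}\leq R\leq K^{1.03}$.

Each reaction $b$ has a moderate cutoff $\chi_b(y)$. It equals $1$ for $|y|\leq1$, and it is supported in $|y|<2$ and in the set where all earlier cutoffs equal $1$. This is possible because $\sum_nJL^{-4}<1$. As $y$ is a parameter in \eqref{env}, the waves entering a zone do not depend on $y\in\supp\chi_b$.

For functions of $\sigma$ we use the algebra norm
\[
\|F\|=\sum_{k\geq0}\frac{r^k}{k!^2}\sup|F^{(k)}|,\qquad r\sim n^{-C_*},
\]
with $C_*$ a large constant. The supremum is over $\R$ or over the \emph{core}, an interval $|\sigma|\leq1-O(JL^{-4})$. We write $F=\OO(B)$ if $\|F\|\leq n^CB$. Our cutoffs in $\sigma$ are of Gevrey class $2$ with transitions of length $L^{-4}$, so the terms $k\geq1$ of their norms add up to $O(rL^4)$.

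Each operation may shorten the core by $O(L^{-4})$ and multiply $r$ by $1-O(L^{-4})$. This is harmless, since a cycle has $O(J)$ operations. With this convention, $F=\OO(B)$ implies $F'=\OO(B)$.

\subsection{Two lemmas}
The pumps of an amplifier are \emph{prepared} if, at $s=1$, they are moderate, bounded, supported in $|v-v_j|\leq S$, and
\[
a_j=e^{i(\alpha_j+\gamma_jv)}+O(L^{-3})\quad\text{for }|v-v_j|\leq(1-L^{-3})S,\ \ y\in\supp\chi_d .
\]
Here $v_j$ is the position of the central ray, $\alpha_j$ is any constant, $\gamma_2=\gamma_3=0$, and $\gamma_1=O(L/S)$ is fixed in Subsection \ref{SA}. The zone of the amplifier is $\{0\leq\tau\leq6,\ |z|\leq\frac12,\ y\in\supp\chi_d\}$.

In both lemmas, $\WW$ is a weight on the zone. It is nondecreasing in $\tau$, is at most $e^{-cL}$ for $\tau\leq\frac18$, and equals $1$ at the exit. Envelopes or sources are \emph{controlled} if they are moderate, and if those of the signal and idler are supported in the zone with all derivatives $O(M\WW)$. We write $\dot I_j=2\re(\bar a_j\dot a_j)$ for the variation of an intensity.

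\begin{lem}[\textbf{amplifier}]\label{LA}
Let the pumps be prepared. Let $d_{\rm out}(z,y,\phi)=O(\delta^{1/2})$ be moderate and supported in $|z|\leq\frac13$, $y\in\supp\chi_d$. There is a controlled solution on $0\leq\tau\leq6$ with $d=d_{\rm out}$ at $\tau=6$ and $\mu_d|d|^2\equiv\mu_{d^*}|d^*|^2$.

The linearized problem, with controlled sources and moderate pump data, has a controlled solution such that $\dot d=0$ at $\tau=6$ and $\mu_d\dot I_d=\mu_{d^*}\dot I_{d^*}$ at $\tau=0$.
\end{lem}

Fix a cutoff $\chi_0$, supported in $(0,L)$ and equal to $1$ on $[1,L-1]$. On the strip of $b$ the gate will have
\begin{equation}\label{gate}
|d|^2=\frac{\mu_{d^*}}{\mu_d}|d^*|^2=RI\,\chi_0(\tau)^2\big(2+\cos(H_b\phi+\vartheta(\tau))\big)\chi_d(y)^2 .
\end{equation}
The zone of $b$ is $\{0\leq\tau\leq L,\ |\sigma|\leq\sigma_0+\tau\max|\eta_j|,\ y\in\supp\chi_b\}$, where $[-\sigma_0,\sigma_0]$ is slightly shorter than the core. We label the inputs $1,2$, the signal $3$ and the idler $4$.

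\begin{lem}[\textbf{gate reaction}]\label{LG}
Suppose that $O(1)$ waves enter the strip over the core, and that there
\begin{equation}\label{flat}
a_j=A_je^{i\varphi_j(\sigma)}(1+\OO(\delta)),
\end{equation}
with constants $A_j\sim I^{1/2}$ and real moderate $\varphi_j$. Let $A_3$ and a real moderate $\varphi_3$ be given, with $p_3A_3^2\sim p_jA_j^2-p_3A_3^2\sim\pp I$ for $j=1,2$. Assume either that $\eta\varphi_j''=\OO(\delta)$ for $j=1,2,3$, or that the four velocities are equal. Then, for a suitable moderate $\vartheta$, there is a controlled solution with the following properties at the exit, where $\chi_b=1$.
\begin{enumerate}
\item The intensities have norm $O(I)$ on the core, and are unchanged on the rays that miss the zone.
\item On a shorter core all the waves have the form \eqref{flat}. Those that entered keep their $\varphi_j$, up to a constant. Each input has lost the flux $p_3A_3^2$.
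\item On that core, $a_3=A_3e^{i\varphi_3}(1+\OO(K^{-10q}))$.
\end{enumerate}
The linearized problem, with controlled sources, moderate data for the inputs and zero data for $3,4$, has a controlled solution, with no loss of derivatives.
\end{lem}

In these lemmas the signal and idler start from negligible nonzero values, the \emph{seeds}. On $0\leq\tau\leq\frac18$ we always interpolate, with a cutoff, between the solution without signal and idler and the solution of the lemma. This makes everything smooth, creates a negligible error and changes nothing downstream. The phases of the gates are computed afterwards. We do the same for the linearized problems.

The lemmas are proved in Subsections \ref{SA} and \ref{SG}. We first use them.

\subsection{One cycle}
Choose any prepared pumps in cycle $n_1$. We show that prepared pumps in cycle $n$ lead to prepared pumps in cycle $n+1$. A pump that has passed its amplifier is called \emph{used}. The first three amplifiers lie at $v=O(1)$, and the fourth at $v=(-2+o(1))\rho$. The slopes then give the following facts.
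\begin{itemize}
\item[(G1)] The only waves of cycle $n$ in $\{s\geq\rho,\ v\leq v_\infty\}$ are the used pumps $a_1$, and they reach $v=v_*+o(1)$ only at $s=(2+o(1))\rho$. The launch idlers do not enter this set. Amplifiers are at least $10^6S$ apart. Hence the waves of an amplifier meet no other wave for $1\leq s\leq s_0+6S$.
\item[(G2)] The only used pumps that cross $\{|x|\leq1,\ t_0/2\leq t\leq\rho\}$ are $a_2,a_3$ of the fourth amplifier. They do so at $t=(\frac47+o(1))\rho$, between $t_{J-1}$ and $t_J$.
\item[(G3)] For $i<J$, the other waves that leave bundle $i$ with generation $i$ move to the left with speed at least $1.9c_i$. They separate from it in time $O(\Theta)\ll t_{i+1}-t_i$ and meet no later generation. Likewise, the outputs of a launch bundle leave generation $J$ before the next bundle arrives.
\end{itemize}

\textit{Step 1: the amplifiers.} Apply Lemma \ref{LA} four times, with nonnegative targets. For $d_3,d_4$ the targets are given by \eqref{gate}; they are allowed by \eqref{geom} and \eqref{small}. For $d_1,d_2$ they are constants times cutoffs in $y$ and to $|\sigma|<1$, with flux $64c_0\delta^4$ at bundle $0$.

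The signal and idler of an amplifier have the same rays. So we may multiply them by $e^{i\varphi(z,y)}$ and $e^{-i\varphi(z,y)}$, or translate $\phi$ by a function of $z$, without affecting the pumps. By the first symmetry we make $d_1,d_2\geq0$ at $t=t_0/2$. By the second, each function $\vartheta$ may be chosen later.

\textit{Step 2: the generations.} Apply Lemma \ref{LG} to each strip in turn, with $\varphi_3=0$. Give generation $i$ the flux $c_0\delta^4\lambda^{-1.01i}$. Each of its modes can feed two reactions, because $2\lambda^{-1.01}<1$.

We check the hypotheses. By (G2) and (G3), for $i\neq J-1$ generation $i$ meets, until the next bundle, only waves that left bundle $i$ with it. Their intensities are translates of functions of $\sigma$ whose norm on $\R$ is $O(I_i)$. So it acquires a phase $\OO(L^4t_i^{2q-1}I_i^q\lambda^{-i})=\OO(1)$, and $\eta\varphi''=\OO(\delta)$ at the next bundle. The same holds for $d_1,d_2$ after $t_0/2$.

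Generation $J-1$ acquires a large moderate phase from the crossing in (G2). This is allowed, because all the velocities in bundle $J$ are equal.

The exponents in the $\OO$ bounds do not grow with $i$. Indeed, by (3), each generation enters the next bundle in the form \eqref{flat} with an error of norm at most $\delta$. The phases it picked up in its own bundle are constants plus functions of norm at most $1$, and we include them in $\varphi_j$.

\textit{Step 3: the launches.} Apply Lemma \ref{LG} with $A_3=A$, which is allowed for $\kappa$ small. Between launch bundles the inputs acquire phases $\OO(1)$ as in Step 2, using translations along the rays of $d_4$.

It remains to choose $\varphi_3$. Follow a core ray of a new pump up to $s=\rho$. A second strip in its own bundle adds a constant plus $\OO(\delta)$ to its phase. After the bundle, the terms without a gate factor add $O(L^4/\rho)$.

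The remaining terms come from the later launch strips and the strips of $d_3$. By \eqref{geom} the pump crosses these one at a time, and the only other wave then present is its partner from the same bundle, if any. By (3) we may replace the pump intensities by $A^2$, with an error $O(\delta)$. The resulting phase $\Phi(\sigma)$ does not depend on any $\vartheta$, so it is known in advance. Translating along each strip, we see that $\Phi$ depends on $\sigma$ only through $g$. Hence
\[
\|\Phi''\|\lesssim\frac{L^4\rho^{2q-2}}{KD^2},\qquad
\eta\|\Phi''\|\lesssim\frac{\delta^{1-q}}{I_J\rho D}\leq\delta .
\]
So we may take $\varphi_3=-\Phi+\gamma_jv_+$. By the choice of $h$, the label $\sigma$ corresponds to $|v_+-v_j|=S_+(|\sigma|+o(L^{-4}))$. Thus the new pumps are prepared.

The bounds on the new pumps do not depend on those of the old ones. All intensities are therefore moderate, uniformly in $n$. So are the remaining phases, which are integrals along rays. The centre of a pump $a_1$ at $s=1$ is the point required in Proposition \ref{P2}.

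\textit{Step 4: the weights.} Extend the weight $\WW_b$ of each reaction by $1$ on the half-space beyond its exit, and by $0$ elsewhere. For modes of cycle $n$ put
\[
W_b=1_{U_n}\WW_b,\qquad W_{b^*}=1_{U_n}\min\big(\WW_b,\ \WW_a: a\text{ an input of }b\big),
\]
with $\WW_a=1$ for the pumps of cycle $n_1$.

Where $\WW_b>0$, each $\WW_a$ is the indicator of a half-space that contains the zone of $b$ and that the rays of $b^*$ do not leave. All the slopes of cycle $n$ exceed $\frac1{10}$. Hence $W_j$ is nondecreasing along the rays of $j$ in $\{v\leq v_\infty\}$, and $a$ is admissible.

Let $\ww$ be equivalent to $j$. Any basis element that occurs in the class of $j$ occurs in the class of a letter of $\ww$. Also, each relation has an even number of letters in each cycle, so $\ww$ has a letter in the cycle of $j$. This gives \eqref{weights}. The next lemma completes the proof of Proposition \ref{P2}.

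\begin{lem}\label{Lstr}
For the family just constructed, $F_j(a)$ is the nonlinearity of the reduced system. For admissible $\dot a$, the two linearizations differ only by terms proportional to the variation of the intensity of a gate.
\end{lem}

\begin{proof}
Consider a term that is nonzero at some point, and the combination of relations that it uses. All the letters of this combination are modes present in $a$ at that point, except at most two: the index $j$ and the factor $\dot a$. Each idler occurs in only one relation. So the coefficients are at most $2q+2$, and, by \eqref{weights}, $\WW_b>0$ for every reaction $b$ involved.

In an amplifier zone only its five modes are present. Using other relations would require three absent letters. This is clear from the idlers if three or more relations are used, and by inspection if one or two are.

Suppose now that an amplifier is involved and $\tau>6$. A launch of one of its pumps would require three absent letters, by (G1). So the combination contains $a_1,a_2,a_2,a_3,d^*$, and either $d$ or, for $d_1,d_2$, an idler of generation $0$. Then $a_2$ or $a_3$ is present. But these two remain on their original rays, since each term in their equations contains one of them. For $\tau>6$ those rays meet none of the other three letters. This is a contradiction.

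If no amplifier is involved, the gates enter only through their intensities, and for a gate mode $F_j$ is a real multiple of $a_j$. Suppose that neither $j$ nor the factor $\dot a$ belongs to a gate. By \eqref{gate} and the choice of $H_b$, the average over the slow phases vanishes unless each reaction $b$ involved has the point in its strip. Since $\WW_b>0$, the point is in the zone of $b$, which meets no other strip.
\end{proof}

\subsection{Proof of Lemma \ref{LA}}\label{SA}
Let $m\in[1,3]$ be the slope of $d$. In the variables $(\tau,z)$ the pumps have speeds $\pm(\frac12+o(1))m$, the signal and idler are at rest, and the coupling is $gS=L(1+O(S))$.

Let $a^0$ be the solution with $d=d^*=0$. For $|z|\leq\frac12$ the two pump slabs overlap from $\tau=0$ to a time $\tau_1(z)\in[\frac14,3]$. A pump ray enters the other slab at a time that is affine in its label. Hence, in the overlap and away from edges of width $O(L^{-3})$, the phases of $a^0$ are affine in $(\tau,z)$ up to $O(L^{-2})$.

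The linearization at $(a^0,0,0)$ has two blocks. The pump block is solved by integrating first the $\dot I_j$ and then the $\dot a_j$. Its inverse is $O(L)$ in the sup norm.

In the other block, multiply $d,d^*$ by $\sqrt{\mu_d},\sqrt{\mu_{d^*}}$ and remove the diagonal terms by unimodular factors. Conjugating the second unknown, we get
\[
\partial_\tau Y_1=\Gamma Y_2,\qquad\partial_\tau Y_2=\bar\Gamma Y_1 .
\]
Up to a unimodular factor, $\Gamma$ is $gS\,a_1^0(a_2^0)^2\overline{a_3^0}$ times a polynomial in the intensities with positive coefficients. Away from the edges its phase is affine up to $O(L^{-2})$. We choose $\gamma_1$ to cancel the coefficient of $\tau$ in this affine function, and we absorb the rest into $Y_2$. Then, for some $\gamma\sim1$,
\[
\int_0^6\big|\Gamma-\gamma L\,1_{\tau<\tau_1(z)}\big|\,d\tau=O(L^{-1}).
\]

Put $\WW=\exp(-\gamma L\max(\tau_1(z)-\tau,0))$. The propagator from $\tau'$ to $\tau\geq\tau'$ is $O(\WW(\tau)/\WW(\tau'))$. The solution with $Y_1=Y_2=\WW$ at $\tau=0$ has $Y_1(6)=1+O(L^{-1})$. So the problem with $Y_1=Y_2$ at $\tau=0$ and $Y_1(6)$ prescribed is uniquely solvable, with a uniform bound in the norm $\sup|Y|/\WW$.

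Impose these conditions on the nonlinear problem, and use the norm
\[
\sup|a-a^0|+\sup(|d|+|d^*|)/\WW .
\]
Each term in the equations for $d,d^*$ contains one of them, so the nonlinearity has second derivative $O(L)$ on the unit ball. The inverse of the linear part is $O(L)$, and the target is $O(\delta^{1/2})$. The contraction principle gives a solution, at which the linearization still has inverse $O(L)$.

Differentiating in $z,y,\phi$ and using the equation for $\tau$-derivatives gives the controlled bounds, for both the nonlinear and the linearized problem. Finally, $\mu_d|d|^2-\mu_{d^*}|d^*|^2$ vanishes at $\tau=0$. It is constant along rays, because the system is Hamiltonian and invariant under $(d,d^*)\mapsto(e^{i\alpha}d,e^{-i\alpha}d^*)$.

\subsection{Proof of Lemma \ref{LG}}\label{SG}

\textit{Step 1: normal form.} Put $\varphi_4=\varphi_1+\varphi_2-\varphi_3$, $B=\chi_0^{2q-2}$, $f_j=p_jA_j^2/(\pp I)$ and
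\[
a_j=(\pp I/p_j)^{1/2}\exp\big(i\varphi_j(\sigma-\eta_j\tau)+i\psi_j(\tau)\big)z_j,\qquad 1\leq j\leq4 .
\]
Sort the terms in the equation for $z_j$ by the number of gate intensities they contain.
\begin{itemize}
\item Those with $q$ of them give $-i(g/g_0)R\chi_0^{2q}z_j$ times a real constant $O(1)$.
\item Those with $q-1$ of them give $(g/g_0)B$ times cubic terms. These are phase rotations and one four-wave term. The coefficient of the latter has the same modulus $\gamma\sim1$ in the four equations, since $\int_0^{2\pi}(2+\cos\phi)^{q-1}\cos\phi\,d\phi>0$. For $z_3,z_4$ its phase is
\[
\vartheta-\tfrac\pi2+\sum\pm\big(\varphi_j(\sigma-\eta_j\tau)+\psi_j\big),
\]
with signs $+,+,-,-$.
\item The others have coefficients $O(1/R)$.
\end{itemize}
By \eqref{small}, $R(g/g_0-1)=\OO(\delta)$. Under either hypothesis of the lemma, $\sum\pm\varphi_j(\sigma-\eta_j\tau)$ is a function of $\tau$ plus $\OO(\delta)$. The other waves present have constant intensities, up to a relative error $\OO(\delta)$.

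Let $Y$ solve
\[
Y'=2\gamma B\,G(Y),\qquad G(Y)=Y\sqrt{(f_1-Y)(f_2-Y)},\qquad Y(L)=f_3 .
\]
Put $(Y_1,Y_2,Y_3,Y_4)=(f_1-Y,f_2-Y,Y,Y)$ and $\WW=\sqrt{Y/f_3}\lesssim e^{-c(L-\tau)}$. Choose $\psi_j$ to cancel the phase rotations evaluated at $g=g_0$, $|z_l|^2=Y_l$ and the constant intensities, with $\psi_1(0)=\psi_2(0)=\psi_3(L)=\psi_4(L)=0$. Then choose $\vartheta$ to cancel the $\tau$-dependent part of the four-wave phase. We get
\begin{equation}\label{normal}
(\partial_\tau+\eta_j\partial_\sigma)z_j=\gamma B\,\mathcal T_j-iB\sum_l\kappa_{jl}(|z_l|^2-Y_l)z_j+\mathcal E_j,
\end{equation}
with real $\kappa_{jl}=O(1)$ and
\[
\mathcal T=(-\bar z_2z_3z_4,\ -\bar z_1z_3z_4,\ z_1z_2\bar z_4,\ z_1z_2\bar z_3).
\]
The $\mathcal E_j$ are polynomials in $z,\bar z$ with coefficients $\OO(\delta)$, and $\mathcal E_3=\mathcal E_4=0$ when $z_3=z_4=0$.

Let $z^\zeta$ solve the ODE obtained by dropping $\eta_j$ and $\mathcal E_j$, with data $(\sqrt{Y_1},\sqrt{Y_2},\zeta\sqrt Y,\bar\zeta\sqrt Y)$ at $\tau=0$. Then $z_j^1=\sqrt{Y_j}$. For $0\leq\zeta\leq1$ we have $|z_3|=|z_4|$ and $|z_j|^2+|z_3|^2\leq f_j$ for $j=1,2$. So $(|z_3|^2)'\leq2\gamma BG(|z_3|^2)$. By comparison,
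\[
|z_3^\zeta|^2\leq Y,\qquad |z_l^\zeta|^2-Y_l=O(\WW^2).
\]

\textit{Step 2: the linear estimate.} Let $\zeta=\chi(\sigma)\chi_b(y)$, where $\chi$ is a cutoff supported in $[-\sigma_0,\sigma_0]$. Linearize \eqref{normal}, without $\mathcal E$, at $z^\zeta$. Measure data, sources and solutions by
\[
\sup\big(|z_1|+|z_2|+(|z_3|+|z_4|)/\WW\big).
\]
We claim that the solution operator has norm at most $n^C$.

Take data and sources of size $1$. Let $E_0,E_1,E_2$ be the suprema in $\sigma$ of
\[
\max_{j=1,2}|\re\bar z_j\dot z_j|,\qquad \max_{j=1,2}|\dot z_j|,\qquad \max_{j=3,4}|\dot z_j|/\WW .
\]
We have $\gamma B|z_1z_2|\leq\WW'/\WW+O(\WW^2)$. Integration along rays gives, in integrated form,
\begin{gather*}
E_0'\lesssim1+(\WW^2+n^C\delta)(E_1+E_2),\\
E_1'\lesssim1+E_0+\WW^2(E_1+E_2),\qquad E_2'\lesssim1+E_1+\WW^2E_2 .
\end{gather*}
The term $n^C\delta$ comes from $\eta_j\partial_\sigma z^\zeta$. It is absent for the ODE, which we treat first in order to bound $\partial_\zeta z^\zeta$.

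For $\tau\leq L-C\log L$ we have $\WW^2\leq L^{-4}$, and the three inequalities give $E_0+E_1+E_2\lesssim L^3$. On the remaining interval Gronwall's inequality costs $L^C$. This proves the claim.

It follows that $z^\zeta$ is analytic in $\zeta$, with radius at least $n^{-C}$. So the terms $k\geq1$ of its norm in $\sigma$ add up to at most $n^Cr$, with $C$ independent of $C_*$. For $C_*$ large the commutators with $\partial_\sigma^k$ can therefore be absorbed, and the claim also holds with the norm $\|\cdot\|$ in $\sigma$.

\textit{Step 3: existence.} Take the seed $\zeta(1+\tilde\zeta(\sigma))$, with any $\tilde\zeta=\OO(\delta)$. Then $z^\zeta$ satisfies \eqref{normal} and the initial conditions up to $\OO(\delta)$, in the weighted norm. By Step 2 and the contraction principle there is a solution $z^\zeta+\OO(\delta)$ on the domain of determinacy of the core. Its signal and idler vanish outside the zone. This gives (1), and (2) holds where $\zeta=1$.

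The estimate of Step 2 persists for the full linearization at this solution. Differentiating in $\sigma,y$ and using the equation for $\tau$-derivatives gives the controlled bounds and the last assertion of the lemma.

\textit{Step 4: choice of the seed.} Change $\tilde\zeta$ by $\dot\zeta=\OO(\delta)$. By Step 2, on a shorter core where $\zeta=1$, this changes $z_3(L)$ by
\[
\mathcal D\dot\zeta+\OO(\delta\|\dot\zeta\|).
\]
Here $\mathcal D$ is the real-linear derivative of $\zeta\mapsto z_3^\zeta(L)$ at $\zeta=1$. By symmetry, $\mathcal D(i)=i\sqrt{f_3}$.

Along $z^1$ the product $z_1z_2\bar z_3\bar z_4$ is positive, so variations of the phases do not enter the variation $\dot Y$ of $|z_3|^2$. Hence $\dot Y/G(Y)$ is constant, up to a negligible error. For $\dot\zeta=1$ we have $\dot Y(0)=2Y(0)$, and so $\re\mathcal D(1)\sim1$. Thus $\|\mathcal D^{-1}\|\leq n^C$.

Take $\dot\zeta=-\mathcal D^{-1}(z_3(L)-\sqrt{f_3})$, times a cutoff. This reduces the error by a factor $n^C\delta$. After $10^4q^2$ such corrections we obtain (3).

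\section{Proof of Proposition \ref{P3}}

We solve the system with $k=0$, in such a way that $\dot a$ on $U_n$ depends only on the sources in a bounded number of neighbouring cycles. The general case follows, since $\eps/\eps_+\leq M$.

By Lemma \ref{Lstr}, a mode that is not taking part in a reaction satisfies
\begin{equation}\label{lin}
\mathcal X_j\dot a_j+ig\Omega_j\dot a_j=\tilde r_j-ig\dot\Omega_ja_j,\qquad \mathcal X_j\dot I_j=2\re(\bar a_j\tilde r_j),
\end{equation}
with $\Omega_j$ and $\dot\Omega_j$ real. For a gate, $\tilde r_j=r_j$. For other modes, $\tilde r_j-r_j$ is proportional to the $\dot I$ of the gates, and outside the zones $\dot\Omega_j$ is a combination of the $\dot I_l$ of the waves present. So we find the $\dot I_j$ first, and then the $\dot a_j$, by integrating along rays. This loses no derivatives. It preserves admissibility, by \eqref{weights} and the monotonicity of the weights.

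\textit{Step 1.} At each amplifier we impose the boundary conditions of Lemma \ref{LA}. Along rays, the derivative of $\mu_d\dot I_d-\mu_{d^*}\dot I_{d^*}$ is a known source. So $\dot I_d$ and $\dot I_{d^*}$ at $\tau=6$ are determined by the sources alone, whatever the variation of the pumps. By \eqref{lin}, the $\dot I$ of the gates, and hence all the $\tilde r_j$, are now known.

\textit{Step 2.} We drop, for the moment, the part $\dot\Omega_j^{\rm u}$ of $\dot\Omega_j$ that involves used pumps, in two places: for $d_1,d_2$ before $t_0/2$, and for generation $J-1$ at the crossing (G2). By (G1)--(G3), these are the only places where a used pump meets a wave on its way to a reaction as an input.

Starting from $\dot d_1=\dot d_2=0$ at $\tau=6$, we use \eqref{lin} and Lemma \ref{LG} alternately. This solves all the gate zones of the cycle, and gives the variations of the next pumps up to their amplifiers. It takes $O(J)$ operations, each of which costs the same factor $M$ in a given $C^l$ norm, and $M^{O(J)}$ is moderate. The variation of the pumps of cycle $n$ has not been used.

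\textit{Step 3.} Step 2, done in all cycles, provides the pump data of every amplifier; in cycle $n_1$ we take zero data at $s=1$. Lemma \ref{LA} now solves the amplifier zones. All the $\dot I_j$ are then known, and so are the $\dot\Omega_j^{\rm u}$.

\textit{Step 4.} We restore the dropped terms by adding $i\varphi_ja_j$ to $\dot a_j$, where $\varphi_j$ is real and $\mathcal X_j\varphi_j=-g\dot\Omega^{\rm u}_j$.

For $d=d_1,d_2$ we take $\varphi_d=0$ after $t_0/2$. In the amplifier zone $\varphi_d$ is a function $\varphi(z,y)$, and we add $-i\varphi(z,y)d^*$ to the idler along its whole rays.

For generation $J-1$ we take $\varphi_j=0$ before the crossing. For each reaction of bundle $J$ we add $i(\varphi_1+\varphi_2)b^*$ to the idler.

In both cases the modes concerned have the same rays. So these additions are infinitesimal symmetries of the reaction, and they change no intensity and no later input. The remaining components of $\dot a$ are then found from \eqref{lin}, those of the gates last.

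\section{Construction of the force $f$}

In this section we prove Theorem \ref{main}. A \emph{profile of order $k$} is a sum $\sum c_\ww e^{i\theta_\ww}$ over words of bounded length. The coefficient $c_\ww$ is a smooth function of $(t,x,y)$ and of the slow phases of the gates in $\ww$, and each of its derivatives is bounded by $M\eps^k\min_{j\in\ww}W_j$. Orders add when profiles are multiplied in $|w|^{2q}w$. We need two facts.

First, by \eqref{weights}, the resonant part of a profile of order $k$ is $\sum r_je^{i\theta_j}$ with $(\eps^{-k}r_j)$ admissible. For such a sum, the linear part of $P$ acts as $-i\mathcal X_j$ on each envelope, up to a profile of order $k+1$. Indeed, the error in the velocities contributes $M\eps^7\eps^{-6}$, the transport in $y$ contributes $M\ell$, and the second derivatives contribute $M\eps^{-12}/N$.

Second, a non-resonant profile of order $k$ can be removed from the error. Expand its coefficients in Fourier series in the slow phases. The terms with $|\mathbf l|>\eps^{-1/2}$ are negligible. Divide each of the others by $N/2$ times the square of its vector. By Proposition \ref{P1} this gives a profile of order $k+1$. Adding it to $w$ cancels the given profile, up to order $k+1$.

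Let $w^{(0)}=\sum a_je^{i\theta_j}$, with $a$ from Proposition \ref{P2}. The resonant part of $Pw^{(0)}$ is of order $1$, up to a negligible error. Removing the non-resonant part gives $w^{(1)}$, with $w^{(1)}-w^{(0)}$ of order $1$.

Suppose that $k\geq1$, that $w^{(k)}-w^{(0)}$ is of order $1$, and that $Pw^{(k)}$ is of order $k$ up to a negligible error. Proposition \ref{P3} gives a correction of order $k$ that cancels the resonant part up to order $k+1$. We then remove the non-resonant part, including the one that this correction creates. This defines $w^{(k+1)}$, and $w^{(k+1)}-w^{(k)}$ is of order $k$.

We now regard the profiles as functions of the original variables. By \eqref{frame} and \eqref{sizes}, all the scale factors, and the cost of one derivative, are at most $N^C$. As in Borel's lemma, put
\[
w=w^{(1)}+\sum_{k\geq1}\chi(s/s_k)\,(w^{(k+1)}-w^{(k)}),
\]
where $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$, and $s_k\to\infty$ fast enough. Then $Pw$ is negligible.

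Let $u_*=sw$, in the variables of \eqref{rosen}. In the variables $(T,X)$ the sets $U_n$ are compact, avoid the excluded generator, and converge to the origin. So, for $T_0$ small, $u_*$ is smooth on
\[
\mathcal C=\{-T_0\leq T\leq0,\ |X|\leq-T\}
\]
away from the vertex. At the points given by Proposition \ref{P2}, $|u_*|$ is comparable to the product of the factors $\rho A$ of the previous cycles. Since $(\rho A)^{2q}\sim\rho K$, the function $u_*$ is unbounded near the vertex. On the other hand, by \eqref{rosen},
\[
f_*=\partial_{TT}u_*-\triangle u_*+|u_*|^{p-1}u_*
\]
tends to zero at the vertex, together with all its derivatives.

Multiply $u_*$ by a cutoff in $T$ that vanishes near $-T_0$ and equals $1$ near $0$. The corresponding force is smooth on the closed convex set $\mathcal C$ and vanishes near its base. By Whitney's extension theorem it extends to a function $f\in C_c^\infty(\{T>-T_0\})$. By uniqueness in backward cones, the solution with zero data at $T=-T_0$ agrees in $\mathcal C$ with the truncated $u_*$ for as long as it exists. Hence it cannot be continued beyond $T=0$. A translation in time gives (1).

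For (2), take as data at $T=-T_1$ a smooth, compactly supported extension of $(u_*,\partial_Tu_*)$ from $|X|\leq T_1$. Multiply $f$ by a cutoff at scale $T_1$ that equals $1$ on $\mathcal C\cap\{T\geq-T_1\}$. The solution lives for a time at most $T_1$. Since $f$ vanishes to infinite order at the origin, the new force tends to zero in every $C^k$ as $T_1\to0$. \qed

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.
\bibitem{ABDP} J. Armstrong, N. Bloembergen, J. Ducuing, P. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962).
\bibitem{BG} H. Bahouri, P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. 121 (1999).
\bibitem{B} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, GAFA, Special Volume (2000).
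\bibitem{BC} T. Buckmaster, J. Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$}, preprint (2024).
\bibitem{CIP} M. Cadiot, A. D. Ionescu, S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{CH} M. Colombo, S. Haffter, \emph{Global regularity for the nonlinear wave equation with slightly supercritical power}, Anal. PDE 16 (2023).
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.
\bibitem{G} M. Grillakis, \emph{Regularity and asymptotic behavior of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990).
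\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).
\bibitem{J} K. J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. 77 (1961).
\bibitem{KM} C. Kenig, F. Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer. J. Math. 133 (2011).
\bibitem{KV} R. Killip, M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).
\bibitem{O} OpenAI, \emph{Finite time blowup for Navier--Stokes}, preprint (2026).
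\bibitem{R} T. Roy, \emph{One remark on barely $\dot H^{s_p}$ supercritical wave equations}, arXiv:0906.0044.
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.
\bibitem{SWZ2} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.
\bibitem{SS} J. Shatah, M. Struwe, \emph{Regularity results for nonlinear wave equations}, Ann. of Math. 138 (1993).
\bibitem{St} M. Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa 15 (1988).
\bibitem{Tlog} T. Tao, \emph{Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data}, arXiv:math/0606145.
\bibitem{Tsys} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016).
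\bibitem{Tnls} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018).
\end{thebibliography}

\end{document}
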